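\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\wrap}{\mathrm{Wrap}}
\newcommand{\runin}[1]{\par\medskip\textbf{#1}}

\title{Constant-Factor Implementation in Advised Strategies:\\
Welfare Guarantees from Posted Prices on Lottery Tickets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For submodular bidders and $m$ items, Cai, Thomas and Weinberg~\cite{CTW20} gave a poly-time mechanism that approximates the optimal welfare within $O((\log\log m)^3)$ in implementation in advised strategies. For truthful mechanisms, whose bidders answer NP-hard demand queries, the ratio has since been lowered to $O(\log\log m)$~\cite{RS26}.

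We obtain a constant approximation in advised strategies. Our mechanism is a finite game, takes polynomial time and communication however the bidders behave, and never pays a bidder. Its advice is deterministic and makes polynomially many value queries. The same constant is guaranteed under every profile of undominated strategies. The mechanism communicates with bidders privately and sells lottery tickets for individual items over $O(\log^* m)$ rounds. Tickets with small winning probabilities, sold early, reduce the bidders' marginal values until a constant number of prices per item is enough.
\end{abstract}

\section{Introduction}\label{sec:intro}

A combinatorial auction divides $m$ items among $n$ bidders with private valuations $v_1,\ldots,v_n$, aiming for disjoint bundles $S_1,\ldots,S_n$ of large welfare $\sum_i v_i(S_i)$. For submodular valuations the algorithmic problem is settled: polynomially many value queries give an $e/(e-1)$-approximation~\cite{Von08}, and no better constant~\cite{MSV08}. Truthful mechanisms with the same resources lose a factor $m^{\Omega(1)}$, even if truthfulness is only required in expectation~\cite{DuV11,DoV16}.

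Cai, Thomas and Weinberg~\cite{CTW20} closed most of this gap by relaxing truthfulness to \emph{implementation in advised strategies}, a form of the algorithmic implementation of Babaioff, Lavi and Pavlov~\cite{BLP09}. The designer publishes an efficient procedure, the advice, which either approves a bidder's tentative strategy or replaces it by an approved strategy that dominates it. The welfare guarantee must hold for all approved strategies. Using the posted-price mechanism of Assadi and Singla~\cite{AS19}, they obtained an $O((\log\log m)^3)$-approximation. Truthful mechanisms with exact demand queries have since reached $O((\log\log m)^2)$~\cite{AKS21} and $O(\log\log m)$~\cite{RS26}. Even a lossless transfer of these analyses to advised strategies would leave a ratio that grows with $m$.

In~\cite{CTW20}, advice stands in for a dominant strategy that is hard to compute. We use the solution concept for a second purpose as well. It lets the mechanism ask a bidder to buy before she knows which offers will follow, and these early purchases make her later behavior predictable.

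\runin{Selling Lottery Tickets.} A natural way to price an item is to take the highest value for it in a random sample of bidders. Few of the remaining bidders value the item more, so a bidder who values it much more will probably find it unsold. The difficulty is that such prices can be far too high. Values for single items ignore substitution, and the resulting prices may add up to $m$ times the optimal welfare.

Suppose, more generally, that the highest marginal values of the items add up to at most $R$ times the optimal welfare. We then need only about $\log R$ prices per item, doubling from a small fraction of the sampled price up to just above it. At each price we sell one \emph{ticket}, which wins the item with probability $1/\mathrm{polylog}\,R$. A bidder who declines a ticket has a small marginal value for the item. A bidder who buys one contributes to the welfare in proportion to her marginal value. So after the sale, the highest marginal values add up to only $\mathrm{polylog}\,R$ times the optimal welfare. After $O(\log^* m)$ repetitions, $R$ is a constant. The fractions of bidders and of supply used by the repetitions form a rapidly convergent series, so the total loss is a constant too.

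\runin{Advice for Early Purchases.} Two obstacles stand between this outline and a dominance argument. First, a bidder may wait for later offers. But she may be put in the next sample, which ends her shopping, so declining a sufficiently cheap ticket is dominated. Second, other bidders may see her purchases and retaliate. We therefore run the sales in separate blocks of bidders, merge the blocks from round to round, and sample whole blocks. Nobody who can learn of a bidder's actions can then affect her offers.

\begin{theorem}\label{thm:main}
For any number of submodular bidders, a poly-time mechanism guarantees an $O(1)$-approximation to the optimal welfare in implementation in advised strategies. The mechanism is finite, uses polynomial communication under all strategies, and makes no payments to bidders. The advice is deterministic and uses only value queries. The guarantee also holds whenever all bidders play undominated strategies.
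\end{theorem}

In Theorem~\ref{thm:main}, messages are private, and advice may consult the tentative strategy's earlier replies. The formal definitions of~\cite{CTW20} are narrower on both points: the state is public, and advice sees one tentative action at a time. We also prove a constant approximation under those exact definitions, for valuations given as circuits (Theorem~\ref{thm:sealed}). That version gives up finiteness.

\subsection{Roadmap}
Section~\ref{sec:prelim} states the solution concept. Section~\ref{sec:mech} presents the mechanism and shows that a bidder cannot influence her own offers. Section~\ref{sec:advice} constructs the advice, and Section~\ref{sec:welfare} proves the welfare guarantee. Section~\ref{sec:sealed} gives the version with a public state.

\subsection{Discussion and Related Work}

\runin{Truthful Combinatorial Auctions.} With demand queries, the ratio of universally truthful mechanisms for submodular bidders has been improved in a long sequence of papers, including~\cite{DNS06,KV12,Dob16,AS19,AKS21}. The latest is the $O(\log\log m)$ bound of Rubinstein and Singla~\cite{RS26}. These results also cover XOS valuations. Our proof does not, since it needs marginal values to fall as a bidder acquires more.

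\runin{Related Solution Concepts.} Nisan and Ronen~\cite{NR07} proposed an earlier relaxation of truthfulness for computationally limited bidders. Jackson~\cite{Jac92} showed that implementation in undominated strategies is almost unrestricted if mechanisms may contain endless chains of ever better strategies, and argued for excluding such mechanisms. This is why finiteness is part of Theorem~\ref{thm:main}. Retaliation as an obstacle to dominance is noted in~\cite{CTW20} and underlies the lower bounds of~\cite{DRV22,Qiu26}.

\runin{Origins of the Techniques.} Selling copies of an item at geometrically increasing prices is due to Bartal, Gonen and Nisan~\cite{BGN03}. Krysta and V\"ocking~\cite{KV12} combined such prices with randomized allocation, and Dobzinski, Fu and Kleinberg~\cite{DFK10} used independent lotteries on items. Pricing from a sample of bidders is standard~\cite{DNS06}. Our bids are elicited by the random-price method of Becker, DeGroot and Marschak~\cite{BDM64}. Our advice is an add-and-delete local search as in~\cite{FMV11}, and it compares marginal values with inflated prices, like the approximate demand oracle of~\cite{CTW20}. What we add is the repeated use of small lotteries to shrink the price range, and the system of merging blocks that makes this compatible with dominance.

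\runin{What Remains Open.} Our ratio is $2^{19}$, which we have not optimized. We do not know whether a mechanism with the properties in Theorem~\ref{thm:main} can reach $e/(e-1)$, or whether it can achieve any constant with a public state. We do not claim that bidders have dominant strategies. Dominance is in expected utility, as in~\cite{CTW20}, and individual rationality holds in expectation over the final lottery.

\section{Implementation in Advised Strategies}\label{sec:prelim}

Let $M$ be the set of $m$ items. Each $v_i:2^M\to\{0,1,\ldots,2^b\}$ is monotone and submodular, with $v_i(\emptyset)=0$. The precision $b$ is known, and ``polynomial'' means polynomial in $n$, $m$ and $b$. Utility is value minus payment. We write $\opt$ for the optimal welfare, so $v_i(M)\le\opt$ for all $i$. For a set function $f$ we write $f(x\mid H)=f(H\cup\{x\})-f(H)$, and $H-x$ means $H\setminus\{x\}$.

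\begin{definition}[Mechanisms and Strategies]
A mechanism tosses coins, exchanges private messages with the bidders, and outputs an allocation and payments. A \emph{history} of a bidder is a sequence of messages to her that ends with a request for a reply and has positive probability under some behavior of the bidders. A \emph{strategy} assigns a legal reply to each history. The mechanism is \emph{finite} if there are finitely many histories and replies. It is \emph{poly-time} if it halts in polynomial time under all strategies.
\end{definition}

A bidder's own earlier replies are determined by her strategy and history, so she gains nothing by conditioning on them. Our guarantees extend to mixed strategies by averaging.

\begin{definition}[Dominance]
For a bidder with valuation $v$, strategy $s'$ \emph{dominates} $s$ if its expected utility is at least that of $s$ against all strategies of the other bidders, and is larger against some.
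\end{definition}

\begin{definition}[Useful Advice]
\emph{Advice} is an algorithm $A$ with value-query access to a valuation $v$. Given a history $h$ and the replies of a tentative strategy $s$ to $h$ and its prefixes, it returns a reply $A^{v,s}(h)$. The advice is \emph{useful} if for all $v$ and $s$:
\begin{enumerate}
\item the strategy $A^{v,s}$ equals $s$ or dominates it; and
\item applying the advice to $A^{v,s}$ returns $A^{v,s}$.
\end{enumerate}
A bidder \emph{follows advice} if her strategy satisfies $A^{v,s}=s$.
\end{definition}

\begin{definition}[Implementation in Advised Strategies]
A mechanism guarantees an $\alpha$-approximation in \emph{implementation in advised strategies} if there is useful poly-time advice such that, for all valuations, the expected welfare is at least $\opt/\alpha$ whenever all bidders follow it.
\end{definition}

The two conditions for usefulness are those of~\cite{CTW20}. The map from $s$ to $A^{v,s}$ is an improvement step in the sense of~\cite{BLP09}.

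\begin{observation}[\cite{CTW20}]\label{obs:undominated}
A bidder who plays an undominated strategy follows every useful advice.
\end{observation}
\begin{proof}
If $s$ is undominated, the first condition forces $A^{v,s}=s$.
\end{proof}

In a finite mechanism every dominated strategy is dominated by an undominated one, so the resulting guarantee in undominated strategies is not vacuous.

\section{The Ticket Auction}\label{sec:mech}

\subsection{Parameters and Tickets}

\runin{Parameters.} Let $a_1=8$ and $a_{r+1}=2^{a_r}$. Let $T$ be the least $r\ge1$ with $2^{a_r}\ge m$, so $T=O(\log^*m)$. The auction has $T$ rounds, and round $t$ has parameter $k_t=a_{T+1-t}$. Thus
\begin{equation}\label{eq:tower}
k_T=8,\qquad k_t=2^{k_{t+1}}\ \ (t<T),\qquad \log_2 m\le k_1\le\max\{8,m\},\qquad \sum_{t=1}^T\frac1{k_t}\le\frac{17}{128}.
\end{equation}
Set
\[
L_t=8k_t,\qquad \mu_t=\frac1{8k_t^4}.
\]
Let $\eta$ be the largest power of two that is at most $\mu_1/(128m)$. Bids are taken from the grid $\Gamma=\{\eta,2\eta,4\eta,\ldots,2^b\}$.

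\runin{Tickets.} Round $t$ has $k_t^2$ blocks. For each item, each block has its own ordered \emph{stack} of $L_t$ tickets. Every ticket of round $t$ is assigned a fixed $\mu_t$ fraction of the \emph{labels} $\{1,\ldots,1/\mu_1\}$, and distinct tickets for the same item get disjoint sets of labels. This is possible because $\mu_t/\mu_1$ is an integer and
\[
\sum_t k_t^2L_t\mu_t=\sum_t 1/k_t<1.
\]
A \emph{drawing} $\omega$ gives each item one label. A ticket wins its item if it contains that label, so each item has at most one winning ticket. Let $R_\omega(H)$ be the set of items won by a set $H$ of tickets.

\runin{The Table.} Advice must never lower a bidder's utility, so it needs to evaluate sets of tickets exactly. For this reason the final drawing is chosen from a short public list. Let $Z$ be the total number of tickets, and let $N$ be the least power of two that is at least $(Z+n+3)/\eta^2$. The \emph{table} consists of $N$ independent uniformly random drawings $\omega_1,\ldots,\omega_N$. Given the table, bidder $i$ values a set of tickets at
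\[
f_i(H)=\frac1N\sum_{r=1}^N v_i\bigl(R_{\omega_r}(H)\bigr).
\]
Each summand is a monotone submodular function of $H$ that vanishes at $\emptyset$, and hence so is $f_i$. One evaluation of $f_i$ takes $N$ value queries.

\subsection{The Mechanism}

The mechanism is Algorithm~\ref{alg:ticket}. There are $k_1^2$ \emph{seats}, and a seat may hold any number of bidders. A block is a set of seats, and its \emph{members} are the bidders in those seats. A bidder is \emph{active} until her block retires. Before the end of the auction she receives only the table, her block numbers and her own menus.

\begin{algorithm}[ht]
\caption{TicketAuction}\label{alg:ticket}
\begin{enumerate}
\item Draw the table and send it to every bidder. Give each bidder an independent uniformly random seat. Initially every item is \emph{open} to every bidder.
\item For $t=1,\ldots,T$:
\begin{enumerate}
\item \textbf{Merge.} If $t=1$, each seat is a block. Otherwise list the surviving blocks of round $t-1$ in order, cut the list into $k_t^2$ equal parts, and merge each part into one block.
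\item \textbf{Bid.} Tell each active bidder $i$ her block number. For each item $j$ open to her, she submits a bid $\beta_{ij}\in\Gamma$ on the last ticket of her block's stack for $j$.
\item \textbf{Retire.} A uniformly random set of $k_t$ blocks retires, and the other blocks survive. Retiring bidders keep their tickets. Let $\theta_j$ be the highest bid on $j$ just made by a retiring bidder, or $\eta$ if there is none.
\item \textbf{Spot sale.} With probability $1/2$, skip this step. Otherwise draw $(i,j,z)$ uniformly from $[n]\times M\times\Gamma$. If $i$ has just retired, $j$ is open to her, and $z<\beta_{ij}$, she buys the ticket she bid on at price $z$.
\item \textbf{Posted-price sale.} In each surviving block, the $\ell$-th ticket $\tau$ of the stack for $j$ has price
\[
p(\tau)=2^{\ell+1-L_t}\,\theta_j .
\]
Visit the members in increasing order of index. At a bidder's turn, every item whose stack is sold out is closed to her for the rest of the auction. Her \emph{menu} lists, with its price, the first unsold ticket for each item still open to her. She buys any subset of the menu.
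\end{enumerate}
\item Choose a uniformly random drawing from the table. Give each item to the holder of its winning ticket, if there is one.
\end{enumerate}
\end{algorithm}

The merging step is well defined. There are $k_{t-1}(k_{t-1}-1)$ surviving blocks, and $k_t^2$ divides $k_{t-1}=2^{k_t}$. By induction, all blocks of one round contain equally many seats.

By~\eqref{eq:tower}, the numbers $1/\mu_1$, $1/\eta$, $Z$ and $N$ are polynomial, and all prices have polynomial bit length. So the mechanism is finite and poly-time. Each bidder replies at most $2T$ times, and all payments go to the seller.

\begin{lemma}\label{lem:insulation}
Fix the mechanism's coins and the strategies of all bidders other than $i$. Then the histories at which $i$ is asked to reply do not depend on her strategy.
\end{lemma}
\begin{proof}
Compare the executions under two strategies of $i$. Blocks and retirements depend only on the coins. Let $X_0=\{i\}$. For each round $t$ in which $i$'s block survives, let $X_t$ consist of $i$ and the members of her block with larger index. Blocks only merge, so $X_{t-1}\subseteq X_t$. We show by induction that, through round $t$, bidder $i$ and all bidders outside $X_t$ receive the same messages in both executions. This is clear for $t=0$.

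The requests for bids in round $t$ contain only block numbers. The bidders who retire in this round lie outside $X_t$, and hence outside $X_{t-1}$. They have the same histories in both executions and make the same bids. So the thresholds $\theta_j$ agree.

A bidder's menu is determined by her history, the thresholds, and the purchases of the earlier members of her block. If she is $i$ or lies outside $X_t$, then all those earlier members lie outside $X_t$. Going through each block in order, we see that they get the same menus and make the same purchases in both executions. Her menu therefore agrees as well.

This completes the induction. In a round in which $i$ retires, she receives only her block number.
\end{proof}

\section{Advice for the Ticket Auction}\label{sec:advice}

The advice enforces one condition on bids and one on purchases. In both definitions, $H$ is the set of tickets that bidder $i$ holds when she is asked to reply.

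\begin{definition}[Accurate Bids]
Let $g=f_i(\tau\mid H)$. A bid $\beta\in\Gamma$ on ticket $\tau$ is \emph{accurate} if $g\le\beta\le\max\{\eta,2g\}$.
\end{definition}

\begin{definition}[Stable Purchases]
A subset $P$ of a menu in round $t$ is \emph{stable} if:
\begin{itemize}
\item[(S1)] $f_i(\tau\mid (H\cup P)-\tau)\ge p(\tau)$ for every $\tau\in P$; and
\item[(S2)] $f_i(\tau\mid H\cup P)\le k_t\,p(\tau)+\eta\,v_i(M)$ for every other ticket $\tau$ on the menu.
\end{itemize}
\end{definition}

By submodularity, (S1) implies
\begin{equation}\label{eq:ir}
f_i(H\cup P)-f_i(H)\ \ge\ \sum_{\tau\in P}p(\tau).
\end{equation}

Our advice $A$ goes through the requests of the given history in chronological order and applies Algorithm~\ref{alg:repair} to each tentative reply. At each request, $H$ is the union of the earlier purchases \emph{after} their repair. The advice returns the last repaired reply.

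\begin{algorithm}[ht]
\caption{Repair}\label{alg:repair}
\begin{itemize}
\item \textbf{Bids.} Keep every accurate bid. Replace any other bid, on a ticket $\tau$, by the least element of $\Gamma$ that is at least $f_i(\tau\mid H)$.
\item \textbf{Purchases.} While $P$ is not stable: if some ticket violates (S1), remove the first such ticket from $P$; otherwise add the first ticket that violates (S2).
\end{itemize}
\end{algorithm}

\begin{proposition}\label{prop:advice}
The advice $A$ is poly-time and useful. A bidder follows it if and only if, at every history, her bids are accurate and her purchases are stable.
\end{proposition}
\begin{proof}
\emph{Running time.} Since $0\le f_i(\tau\mid H)\le 2^b$, the replacement bid exists, and it is accurate. For purchases, consider the quantity $f_i(H\cup P)-\sum_{\tau\in P}p(\tau)$. It never exceeds $v_i(M)$. Removals increase it, and each addition increases it by more than $\eta\,v_i(M)$. By~\eqref{eq:ir}, it is nonnegative just before the first addition. So there are at most $1/\eta$ additions, and at most $m+1/\eta$ removals.

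\emph{Fixed points.} Repair leaves a reply unchanged exactly when it is accurate or stable, and its output always has this property. Induction on the length of the history gives the stated characterization. It also shows that applying the advice a second time changes nothing.

\emph{Dominance.} Transform $s$ into $A^{v_i,s}$ by treating the histories in order of increasing length, and performing the steps of Repair one at a time. A step changes the reply at a single history $h$. The prefixes of $h$ have already been treated, so the set $H$ used by Repair is the set that the bidder holds at $h$.

Fix the other bidders' strategies. By Lemma~\ref{lem:insulation}, the step does not change which histories occur. If $h$ does not occur, the step has no effect. Suppose that $h$ has positive probability and belongs to round $t$. We show that the step strictly increases expected utility conditional on $h$.

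Suppose first that the step replaces a bid on a ticket $\tau$, and let $g=f_i(\tau\mid H)$. If the bidder survives this round, her later histories and replies are unchanged, and so is her utility. If she retires, only the spot sale is affected. The coins for retirement and for the spot sale are independent of $h$. Hence the part of her conditional expected utility that depends on this bid $\beta$ is
\[
\frac{1}{2k_t\,nm\,|\Gamma|}\sum_{z\in\Gamma:\ z<\beta}(g-z).
\]
The sum includes all positive terms exactly when $\beta\ge g$. It excludes all negative terms exactly when $\beta=\eta$ or $\beta/2\le g$. So its maximizers are precisely the accurate bids, and the step is a strict improvement.

Now suppose that the step changes a purchase $P$. Let $Y$ be the random set of tickets that the bidder acquires in later rounds. Her later histories and replies are unchanged, so $Y$ and the payments for it are unchanged. If the step removes $\tau$, her gain is
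\[
p(\tau)-\E\bigl[f_i(\tau\mid (H\cup P\cup Y)-\tau)\bigr]\ \ge\ p(\tau)-f_i(\tau\mid (H\cup P)-\tau)\ >\ 0,
\]
by submodularity and the failure of (S1).

For an addition, we first note that $\Pr[Y=\emptyset\mid h]\ge1/k_t$. This is trivial if $t=T$. If $t<T$, then with probability $1/(2k_{t+1})\ge1/k_t$ her block retires in the next round and the spot sale is skipped. So by monotonicity and the failure of (S2), adding $\tau$ gains
\[
\E\bigl[f_i(\tau\mid H\cup P\cup Y)\bigr]-p(\tau)\ \ge\ \frac{f_i(\tau\mid H\cup P)}{k_t}-p(\tau)\ >\ 0.
\]

Thus no step lowers expected utility against any strategies of the others. If $A^{v_i,s}\ne s$, a step is performed at some history $h$. By the definition of a history and Lemma~\ref{lem:insulation}, some strategies of the others give $h$ positive probability whatever $i$ does. Against those strategies the improvement is strict.
\end{proof}

\begin{observation}\label{obs:ir}
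If bidder $i$ follows advice and ends with tickets $H_i$, her total payment is at most $f_i(H_i)$.
\end{observation}
\begin{proof}
Sum~\eqref{eq:ir} over her purchases. If she also buys in a spot sale, then $\eta\le z<\beta$. Accuracy gives $z\le\beta/2\le g$, where $g$ is her marginal value for that ticket.
\end{proof}

\section{Welfare Guarantees for the Ticket Auction}\label{sec:welfare}

Throughout this section all bidders follow advice. We may assume $\opt\ge1$, since values are integers and the case $\opt=0$ is trivial. Let $H_i$ be the final set of tickets of bidder $i$, and let
\[
W=\sum_i f_i(H_i).
\]
This is the expected welfare over the final drawing, so $W\le\opt$. By Observation~\ref{obs:ir}, the total revenue is at most $W$.

The proof has two parts. Each bidder is likely to keep access to any given item, and the marginal values of the bidders who keep access are eventually small.

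\subsection{Items Usually Stay Open}

\begin{lemma}\label{lem:open}
Fix any table, a bidder $i$ and an item $j$. With probability at least $47/64$, bidder $i$ never retires and $j$ is never closed to her.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:insulation}, this event does not depend on $i$'s strategy. So we may let her use the \emph{null strategy}, which always bids $\eta$ and buys nothing. She then has no effect on thresholds or stacks, and the rest of the execution is independent of her seat.

Call a block \emph{spoiled} if it retires, or if it sells the last ticket of its stack for $j$ in the posted-price sale. The event holds if $i$'s seat lies in no spoiled block.

Consider round $t$, write $k=k_t$, and condition on everything before the retirement step. The \emph{top bid} of a block is the highest bid of its members on $j$, or $\eta$ if there is none. Then $\theta_j$ is the largest top bid of a retiring block.

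Suppose a surviving block sells its last ticket $\tau$ for $j$, whose price is $2\theta_j$. The buyer $i'$ is not $i$, so she follows advice. Let $H$ be her tickets at the start of the round and $P$ her purchase. Accuracy, submodularity and (S1) give
\[
\beta_{i'j}\ \ge\ f_{i'}(\tau\mid H)\ \ge\ f_{i'}(\tau\mid (H\cup P)-\tau)\ \ge\ 2\theta_j\ >\ \theta_j.
\]
Order the $k^2$ blocks by decreasing top bid, breaking ties by block number. This order is fixed before the retirement step, and we have shown that a spoiled surviving block precedes all $k$ retiring blocks. The expected number of positions before the first element of a uniformly random $k$-subset of $k^2$ positions is $(k^2-k)/(k+1)<k$. So fewer than $2k$ blocks are spoiled in expectation.

Each block of the round contains at most a $1/k^2$ fraction of all seats. Bidder $i$'s seat is uniform and independent of the spoiled blocks. By~\eqref{eq:tower}, it lies in a spoiled block of some round with probability at most $\sum_t 2/k_t\le17/64$.
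\end{proof}

\subsection{Marginal Values Shrink}

To compare tickets of different rounds, we pass from the table to a uniformly random drawing $\omega$. Define
\[
F_i(H)=\E_\omega\bigl[v_i(R_\omega(H))\bigr],\qquad
d_{ij}(H)=\E_\omega\bigl[v_i(j\mid R_\omega(H)-j)\bigr].
\]
The labels of different items are independent, and tickets for the same item have disjoint labels. So for every $H$ and every round-$t$ ticket $\tau$ for item $j$,
\[
F_i(\tau\mid H-\tau)=\mu_t\,d_{ij}(H).
\]
Call the table \emph{good} if $|f_i(H)-F_i(H)|\le\eta\,v_i(M)$ for all $i$ and all sets of tickets $H$. For a good table,
\begin{equation}\label{eq:close}
\bigl|f_i(\tau\mid H-\tau)-\mu_t\,d_{ij}(H)\bigr|\ \le\ 2\eta\,\opt .
\end{equation}

\begin{lemma}\label{lem:table}
The table is good with probability at least $0.99$.
\end{lemma}
\begin{proof}
Each $f_i(H)$ is an average of $N$ independent variables in $[0,v_i(M)]$ with mean $F_i(H)$. By Hoeffding's inequality and a union bound, the failure probability is at most $n2^Z\cdot2e^{-2N\eta^2}\le2e^{-6}<0.01$.
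\end{proof}

Let $H_i^t$ be bidder $i$'s tickets at the end of round $t$, with $H_i^0=\emptyset$. Let $I_j^t$ be the set of bidders who are active at that time and to whom $j$ is still open. Define
\[
\Phi_t=\sum_{j\in M}\ \max_{i\in I_j^t}\ d_{ij}(H_i^t),
\]
where an empty maximum is zero. Since $d_{ij}(\emptyset)=v_i(\{j\})$, we have $\Phi_0\le m\cdot\opt$.

\begin{lemma}\label{lem:shrink}
If the table is good, then in every execution and for every $t=1,\ldots,T$,
\[
\Phi_t\ \le\ 9k_t^5\,W+\opt/8.
\]
\end{lemma}
\begin{proof}
Fix $t$ and write $k,L,\mu$ for $k_t,L_t,\mu_t$. We first bound the thresholds. A bidder $i$ who bids on $j$ in round $t$ belongs to $I_j^{t-1}$. By accuracy and~\eqref{eq:close}, her bid is at most
\[
\eta+2\bigl(\mu\,d_{ij}(H_i^{t-1})+2\eta\,\opt\bigr)\ \le\ 2\mu\,d_{ij}(H_i^{t-1})+5\eta\,\opt.
\]
The default threshold $\eta$ is also at most $5\eta\,\opt$. Therefore
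\begin{equation}\label{eq:theta}
\sum_j\theta_j\ \le\ 2\mu\,\Phi_{t-1}+5m\eta\,\opt.
\end{equation}

For each $j$ with $I_j^t\ne\emptyset$, let $i(j)$ attain the maximum in $\Phi_t$. Item $j$ is still open to her, so her menu in round $t$ had a ticket $\tau_j$ for it. Put
\[
g_j=f_{i(j)}\bigl(\tau_j\mid H^t_{i(j)}-\tau_j\bigr).
\]
By~\eqref{eq:close}, $\mu\,\Phi_t\le\sum_j g_j+2m\eta\,\opt$. We split this sum according to whether $i(j)$ bought $\tau_j$.

\emph{Bought tickets.} Submodularity gives $\sum_{\tau\in H}f_i(\tau\mid H-\tau)\le f_i(H)$ for every $i$ and $H$. So these terms add up to at most $\sum_i f_i(H_i^t)\le W$.

\emph{Declined tickets.} Here (S2) gives $g_j\le k\,p(\tau_j)+\eta\,\opt$. Prices double along a stack, so $p(\tau_j)$ equals the first price $2^{2-L}\theta_j$ plus the prices of all tickets before $\tau_j$ in its stack. All of those tickets were sold. Different items have different stacks, and the total revenue is at most $W$. So these terms add up to at most
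\[
kW+k\,2^{2-L}\sum_j\theta_j+m\eta\,\opt.
\]

Combining the two cases with~\eqref{eq:theta}, and using $k\,2^{2-L}\le1$, we get
\[
\mu\,\Phi_t\ \le\ (k+1)W+\mu\,k\,2^{3-L}\,\Phi_{t-1}+8m\eta\,\opt.
\]
Now $(k+1)/\mu=8k^4(k+1)\le9k^5$, and $8m\eta/\mu\le1/16$ because $\mu\ge\mu_1$. Hence
\begin{equation}\label{eq:rec}
\Phi_t\ \le\ 9k^5\,W+k\,2^{3-8k}\,\Phi_{t-1}+\opt/16.
\end{equation}

We finish by induction, with the hypothesis $\Phi_{t-1}\le10\cdot2^{5k_t}\,\opt$. It holds for $t=1$ because $m\le2^{k_1}$. Under this hypothesis the middle term of~\eqref{eq:rec} is at most $80k\,2^{-3k}\,\opt\le\opt/16$, which proves the lemma for $t$. Since $W\le\opt$, we also get $\Phi_t\le10k_t^5\,\opt$. For $t<T$ this is the next hypothesis, as $k_t=2^{k_{t+1}}$.
\end{proof}

\subsection{Formal Statement of Main Result}

\begin{theorem}\label{thm:formal}
TicketAuction is finite and poly-time, and never pays a bidder. The deterministic advice $A$ is useful and runs in polynomial time with value queries. If all bidders are submodular and follow $A$, then each has nonnegative expected utility, and the expected welfare is at least $2^{-19}\cdot\opt$.
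\end{theorem}
\begin{proof}
After Section~\ref{sec:mech}, Proposition~\ref{prop:advice} and Observation~\ref{obs:ir}, only the welfare bound remains. Condition on a good table. Let $O_1,\ldots,O_n$ be an optimal allocation, and let
\[
O_i'=\{j\in O_i:\ i\in I_j^T\}.
\]

Order the items of each $O_i$, and let $q_j\ge0$ be the marginal value of $j$ under $v_i$ given the preceding items of $O_i$. Then $\sum_{j\in O_i}q_j=v_i(O_i)$, and submodularity gives $v_i(O_i')\ge\sum_{j\in O_i'}q_j$. By Lemma~\ref{lem:open},
\begin{equation}\label{eq:lower}
\E\Bigl[\sum_i v_i(O_i')\Bigr]\ \ge\ \frac{47}{64}\,\opt.
\end{equation}

For every set $R$ of items, monotonicity and submodularity give
\[
v_i(O_i')\ \le\ v_i(R)+\sum_{j\in O_i'}v_i(j\mid R-j).
\]
Take $R=R_\omega(H_i^T)$ and average over a uniformly random drawing $\omega$. This gives
\[
v_i(O_i')\ \le\ F_i(H_i^T)+\sum_{j\in O_i'}d_{ij}(H_i^T).
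\]
The sets $O_i'$ are disjoint, so at most $m$ of them are nonempty. We sum over those, use that the table is good, and apply Lemma~\ref{lem:shrink} with $k_T=8$:
\begin{equation}\label{eq:upper}
\sum_i v_i(O_i')\ \le\ W+m\eta\,\opt+\Phi_T\ \le\ (9\cdot2^{15}+1)\,W+\frac{17}{128}\,\opt.
\end{equation}
Compare~\eqref{eq:lower} with~\eqref{eq:upper}, and remove the conditioning by Lemma~\ref{lem:table}:
\[
\E[W]\ \ge\ 0.99\cdot\frac{77}{128}\cdot\frac{\opt}{9\cdot2^{15}+1}\ \ge\ 2^{-19}\cdot\opt.\qedhere
\]
\end{proof}

Theorem~\ref{thm:formal} and Observation~\ref{obs:undominated} together prove Theorem~\ref{thm:main}.

\section{Advised Strategies with a Public State}\label{sec:sealed}

In the formal model of~\cite{CTW20}, a strategy maps the full state of the mechanism to an action. Advice receives the valuation, the current state and one tentative action. A mechanism is poly-time if it makes polynomially many state updates, each computable in polynomial time. We fit our auction into this model by collecting whole strategies as sealed bids. Valuations are now given to the advice as circuits, which~\cite{CTW20} allows, and running times are also polynomial in the sizes of the circuits involved.

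\begin{theorem}\label{thm:sealed}
In the model of~\cite{CTW20}, with submodular valuations given as circuits, there is a poly-time mechanism that guarantees a $2^{20}$-approximation in implementation in advised strategies. It consists of one simultaneous move and never pays a bidder.
\end{theorem}
\begin{proof}
If $n=1$, give the bidder all items. Otherwise each bidder either abstains or submits a Boolean circuit $C$. The circuit describes a strategy $s_C$ for TicketAuction: it maps a history, padded to a fixed polynomial length, to a reply. An illegal reply is read as the reply of the null strategy, and abstention is read as the null strategy itself. The mechanism then tosses a fair coin.
\begin{itemize}
\item On heads, it simulates TicketAuction with these strategies and returns the outcome.
\item On tails, if one circuit is strictly larger than all other submitted circuits, its sender gets $M$ at price $1/2$. Otherwise nothing is sold.
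\end{itemize}
The second branch serves only to make dominance strict when the advice replaces a circuit by one that happens to behave identically.

Given $v$ and $C$, we can construct in polynomial time a circuit $\wrap(v,C)$ for the strategy $A^{v,s_C}$. We place a marked copy of $C$ at its start. Then $\wrap(v,C)$ is strictly larger than $C$, and we can test in polynomial time whether a given circuit equals $\wrap(v,C)$ for some $C$.

If $v(M)=0$, the advice is to abstain. Abstention has utility zero. Any circuit has utility at most zero, and negative utility when the others abstain. So abstention dominates every circuit.

If $v(M)\ge1$, the advice keeps any action of the form $\wrap(v,C)$. It replaces any other circuit $C$ by $\wrap(v,C)$, and it replaces abstention by $\wrap(v,C_0)$, where $C_0$ describes the null strategy. By Proposition~\ref{prop:advice}, a replacement does not lower expected utility on heads. On tails, winning has utility at least $1/2$, and the new action wins whenever the old one does. A replaced circuit $C$ does strictly worse than its replacement when one opponent submits $C$ and the rest abstain. Abstention does strictly worse when all opponents abstain.

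In both cases a second application of the advice changes nothing, so the advice is useful. If all bidders follow it, every simulated strategy follows $A$. Indeed, $A^{v,s_C}$ is a fixed point of $A$, and so is the null strategy when $v(M)=0$. Theorem~\ref{thm:formal} now gives expected welfare at least $\frac12\cdot2^{-19}\cdot\opt$.
\end{proof}

This mechanism accepts circuits of every size, so it is not finite. Our claims about finiteness and undominated strategies concern TicketAuction only.

\end{document}
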